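# Finite-time blow-up for the SQG equation with a smooth force

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a solution of the inviscid surface quasi-geostrophic (SQG) equation that starts from rest and becomes singular in finite time. It is driven by a compactly supported force that is $C^\infty$ in space and time, through the singular time. The same holds for every generalized SQG equation with exponent $0<\beta<2$, on the plane and on the torus. Thus global regularity with smooth forcing, which holds for the 2D Euler equation ($\beta=0$), fails for every other member of the family.

## 1. Introduction

For $0<\beta<2$ consider
$$\partial_t\theta+u[\theta]\cdot\nabla\theta=f,\qquad u[\theta]=\nabla^\perp(-\Delta)^{\beta/2-1}\theta. \tag{1}$$
The case $\beta=1$ is SQG, and $0<\beta<1$ gives the modified SQG equations. Whether smooth SQG solutions can become singular has been a central question since Constantin, Majda and Tabak [1]. Critical dissipation prevents singularities [2, 3]. With supercritical dissipation, Kiselev [4] proved eventual regularity for SQG and modified SQG, and noted that it is unknown whether singularities form at all.

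**Previous results.**

- He and Kiselev [5] constructed SQG solutions whose derivatives either blow up or grow at least exponentially.
- Blow-up is known for infinite-energy SQG solutions [6]. For small $\beta$ it is known in the presence of a boundary [7, 8] and for touching patches [9].
- The closest result is due to Córdoba, Domínguez, Lucas-Manchón and Martínez-Zoroa [10]. They prove blow-up for $1<\beta<2$ with a force in $L^1_tH^s_x$, where $s$ is slightly above the well-posedness threshold $1+\beta$. Their mechanism does not reach SQG.
- For the porous media, Boussinesq and 3D Euler equations, the layer cascades of Córdoba and Martínez-Zoroa [11] have led to blow-up with smooth forces [11, 12, 13]. For porous media and 3D Euler they have also led to blow-up without force [14, 15]. These constructions amplify the amplitude of a short wave. As explained in [10], that mechanism is absent from (1), because the velocity multiplier is odd.

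**Theorem 1.** *Let $0<\beta<2$, and let the spatial domain be $\mathbb R^2$ or $\mathbb T^2$. There are a compactly supported force $f$, of class $C^\infty$ in $(t,x)$ for all $t\in\mathbb R$, and a smooth solution $\theta$ of (1) on $0\le t<1$, with $\theta(0)=0$ and support in a fixed compact set, such that*
$$\limsup_{t\uparrow1}\,(1-t)\|\nabla u[\theta(t)]\|_\infty=\infty .$$
*If $\beta\le1$, in particular for SQG, then also*
$$\lim_{t\uparrow 1}\|\nabla\theta(t)\|_\infty=\infty,\qquad \int_0^1\|\nabla\theta(t)\|_\infty\,dt=\infty .$$
*The solution stays bounded in $C^{\beta-\epsilon}$ for every $\epsilon\in(0,\beta)$.*

To my knowledge, for $\beta\le1$ no blow-up of smooth finite-energy solutions without boundary was known, even with a force that merely lies in a well-posedness class. For $\beta>1$ the theorem replaces the force of [10] by a smooth one. The unforced problem and the supercritical dissipative problem are not settled here.

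**The mechanism.** We repeat a cycle with two parts.

1. A saddle point compresses a tiny oscillating blob, inserted by the force, into a filament. Locally the filament is a very strong parallel shear flow.
2. This shear has a mode with small growth rate $\sigma$ whose critical layer lies where $\theta$ is constant. An extremely small seed grows to an amplitude $\mu$ with $\sigma^2\ll\mu\ll\sigma^{3/2}$. The upper bound lets us solve the equation to any order. The lower bound means that the Kelvin cat's eyes of the wave, which turn at rate $\sqrt\mu$, turn many times before the amplitude changes. They contain a new and much stronger saddle.

The layered framework and the use of high-order correctors come from [11]. Smoothing between steps to avoid loss of derivatives is used in [12]. Cascades of filament instabilities were proposed numerically as a route to SQG blow-up in [16]. Finding unstable modes near a neutral one is a classical idea (see [17]), and high-order expansion along an unstable mode follows Grenier [18].

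## 2. Reduction to one step

We work on $\mathbb R^2$ until §8 and move the blow-up time to $t=0$. Write $x^\perp=(-x_2,x_1)$ and
$$\mathcal E(\theta)=\partial_t\theta+u[\theta]\cdot\nabla\theta .$$
The operator $u[\cdot]$ has symbol $m(\xi)=i\xi^\perp|\xi|^{\beta-2}$ and principal value kernel $K(x)=c\,x^\perp|x|^{-2-\beta}$. In particular, $\|u[\theta]\|_\infty\le C\|\theta\|_{C^1_x}$ when $\theta$ is supported in $B(0,2)$.

We also use the following estimate. Let $a$ be supported in a disc of radius $\rho$, with $|\partial^\gamma a|\le\rho^{-|\gamma|}$ for $|\gamma|\le J+4$. If $\rho|\xi|\ge1$, then
$$\Big\|u[ae^{i\xi\cdot x}]-e^{i\xi\cdot x}\sum_{|\gamma|<J}\frac{\partial^\gamma m(\xi)}{\gamma!}(-i\partial)^\gamma a\Big\|_\infty\le C|\xi|^{\beta-1}(\rho|\xi|)^{-J}. \tag{2}$$
Indeed, $|\hat a(\zeta)|\le C\rho^2(1+\rho|\zeta|)^{-J-4}$, and the Taylor remainder of $m(\xi+\zeta)$ is at most $C|\xi|^{\beta-1-J}|\zeta|^J+\mathbf 1_{|\zeta|>|\xi|/2}|\xi+\zeta|^{\beta-1}$. Integrating the product gives (2).

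Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$. Fix $0\le\psi\in C_c^\infty((0,1)\times B(0,1))$ with integral one, and put $\psi_\ell=\ell^{-3}\psi(\cdot/\ell)$. Space-time convolution with $\psi_\ell$ uses only past times. Let $Q=[-10,10]^2$.

**Definition.** Let $L$ be large, $R=e^{\sqrt L}$ and $\kappa=L^{-3}$. A *stage of length $L$* consists of:

- a function $\theta\in C^\infty((-\infty,0]\times\mathbb R^2)$ supported in $[-1,0]\times B(0,2)$;
- a rate $\lambda\in[L,R]$, which defines the *window* $[-\tau,0]$ with $\tau=L/\lambda$;
- a matrix $\Gamma$ with $\|\Gamma^{\pm1}\|\le R$ and a smooth curve $c(t)$, which define the *zone* $Z_t=c(t)+\Gamma Q\subset B(0,2)$ for $t$ in the window.

These must satisfy three conditions.

**(S1)** $\|\partial_{t,x}^\gamma\theta\|_\infty\le\|\partial^\gamma\psi\|_{L^1}R^{|\gamma|+1}$ for all $\gamma$.

**(S2)** For $t$ in the window, $\theta(t)$ is constant on $Z_t$. If $\beta\le1$, then also $\|\nabla\theta(t)\|_\infty\ge\lambda$.

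**(S3)** In the variables $s=\lambda t$, $x=c(t)+\Gamma z$, the velocity $V=\lambda^{-1}\Gamma^{-1}(u[\theta]-\dot c)$ satisfies
$$\|V(s,\cdot)-(z_2,\;e^{\kappa s}\sin z_1)\|_{C^1(Q)}\le\kappa^3\qquad(-L\le s\le0).$$

**Proposition 2.** (a) *There are stages of every sufficiently large length.*

(b) *For each integer $r\ge2$ there is $L_*(r)$ with the following property. Every stage $\theta$ of length $L\ge L_*(r)$ has a successor stage $\theta'$ with $L'\ge2L$, $\tau'\le\tau/2$ and $Z'_t\subset Z_t$. The difference $\theta'-\theta$ is supported in $\{t\ge-\tau,\ x\in Z_t\}$, and*
$$\|\mathcal E(\theta')-\mathcal E(\theta)\|_{C^r_{t,x}}+\sup_t\|\theta'-\theta\|_{C_x^{\beta-\beta/r}}\le1/L .$$

**Proof of Theorem 1.** Start from a stage $\theta_1$ with $L_1\ge L_*(2)$. Obtain $\theta_{i+1}$ from $\theta_i$ by (b), using the largest $r=r_i\le i+1$ with $L_*(r)\le L_i$. Then $r_i\to\infty$ and $\sum1/L_i<\infty$.

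Hence $\mathcal E(\theta_i)$ converges in every $C^r((-\infty,0]\times\mathbb R^2)$ to a compactly supported function $f$. By Seeley's extension theorem for smooth functions on a closed half-space [19], $f$ extends to an element of $C_c^\infty(\mathbb R^3)$.

The limit $\theta=\lim\theta_i$ equals $\theta_i$ for $t\le-\tau_i$, and $\tau_i\to0$. So $\theta$ is a smooth solution of (1) for $t<0$, it vanishes at $t=-1$, and it obeys the Hölder bounds.

By (S3), $\nabla u[\theta]$ has an eigenvalue at least $\lambda_i/2$ at the point $(-\tau_i,c_i(-\tau_i))$. Thus $\tau_i\|\nabla u[\theta(-\tau_i)]\|_\infty\ge L_i/2\to\infty$.

Let $\beta\le1$. The large gradient in (S2) occurs outside the zone, where no later step changes $\theta_i$. So $\|\nabla\theta(t)\|_\infty\ge\lambda_i$ on $[-\tau_i,0)$. Since $\lambda_i\tau_i=L_i\to\infty$, the remaining claims follow. ∎

## 3. Deformation in a slowly strengthening pendulum

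The filament leaves the saddle, and we must control it along its whole length. The factor $e^{\kappa s}$ traps departing particles inside the cat's eyes, where they are stretched only polynomially in $L$.

In this section constants are absolute and $L$ is large. Let $V$ be divergence-free, continuous in $s$ with values in $C^1(Q)$, and satisfy (S3) with $2\kappa^3$ in place of $\kappa^3$. Consider the trajectories with $|z(-L)|\le\kappa$. For each one, let $s_*$ be the first time at which $|z_1|=1$, with $s_*=0$ if there is none. Put
$$\nu(s)=\exp(L+\min(s,s_*)),$$
and let $\Phi(s',s)$ be the propagator of $\dot\xi=\nabla V(s,z(s))\,\xi$.

**Lemma 3.**

(a) *These trajectories stay in $[-7,7]\times[-3,3]$. For $s\le s'$,*
$$\|\Phi(s',s)\|\le CL^4\frac{\nu(s')}{\nu(s)},\qquad|\Phi(s,-L)(1,1)|\ge\frac{\nu(s)}{CL^4}.$$

(b) *Some trajectory starting at a point $(a,a)$ with $|a|\le\kappa/8$ has $s_*=0$.*

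(c) *Consider the trajectories that lie at time $s$ in a given closed disc of radius $\rho\le L^{-20}$. Their values $\nu(s)$ agree up to a factor $L^C$, and their positions fill an area at most $L^C\rho/\nu(s)$.*

**Proof.** *Trapping.* The energy $H=z_2^2/2+e^{\kappa s}(\cos z_1-1)$ satisfies
$$\dot H=-\kappa e^{\kappa s}(1-\cos z_1)+O(\kappa^3)$$
in $Q$. Hence $-3\kappa L\le H\le2\kappa^2$ and $|z_2|\le2.1$. Before reaching $|z_1|=1$, a trajectory spends time at least $1/6$ in $\frac12\le|z_1|\le1$. Afterwards, therefore, $H\le-c\kappa$. Since $H\ge0$ on the lines $z_1\in2\pi\mathbb Z$, the trajectory stays in the stated rectangle.

*Before $s_*$.* The symmetric part of $\nabla V$ has norm at most $1+O(\kappa^3)$, so $\|\Phi(s',s)\|\le Ce^{s'-s}$. Also $\frac d{ds}(z_1z_2)\ge z_1^2/2-C\kappa^3$, so $\int_{-L}^{s_*}z_1^2\,ds\le C$.

Consider any system
$$\dot\xi=\Big[\begin{pmatrix}0&1\\a(s)&0\end{pmatrix}+O(\kappa^2)\Big]\xi,\qquad \tfrac12\le a\le1,\quad\int(1-a)\,ds\le C,$$
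with $\xi(-L)$ parallel to $(1,1)$. The cone $\frac12\le\xi_2/\xi_1\le2$ is invariant. In it, $|\xi_1+\xi_2|$ increases, with logarithmic derivative $1+O(1-a)+O(\kappa^2)$. Thus
$$C^{-1}e^{L+s}\le|\xi(s)|/|\xi(-L)|\le Ce^{L+s}. \tag{3}$$
Since $\kappa L^2\le1$, this applies before $s_*$ to the linearized equation and to the difference of two trajectories. It also applies to a trajectory itself while $|z|\ge\kappa/20$.

*After $s_*$.* Put
$$\zeta=e^{-\kappa s/2}\big(z_2,\;e^{\kappa s}\sin z_1-\tfrac\kappa2z_2\big).$$
The bounds $-3\kappa L\le H\le-c\kappa$ give $c\sqrt\kappa\le|\zeta|\le C$. Differentiating,
$$\dot\zeta_1=\zeta_2+O(\kappa^3),\qquad\dot\zeta_2=(e^{\kappa s}\cos z_1+\kappa^2/4)\,\zeta_1+O(\kappa^3).$$
So $\dot\zeta=\mathsf A\zeta$ for a traceless matrix $\mathsf A=\nabla V+O(\kappa^2)$.

Write any solution of $\dot\xi=\mathsf A\xi$ as $p\zeta+q\zeta^\perp/|\zeta|^2$. Then $q$ is constant and $|\dot p|\le C|q|/|\zeta|^2$. The propagator of $\mathsf A$ is therefore bounded by $CL/\kappa=CL^4$, in both time directions. Since $L^4\cdot\kappa^2\cdot L\le1$, Duhamel's formula and Gronwall's inequality give:

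$(\ast)$ *On $[s_*,0]$, every system with matrix $\nabla V(s,z(s))+O(\kappa^2)$ has propagator bounded by $CL^4$, in both time directions.*

Together with the bounds before $s_*$, this proves (a).

For (b), by (3) the trajectories from $\pm(\kappa/8,\kappa/8)$ reach $z_1=\pm1$ before time $0$. Such crossings are transversal, because $H$ is small. So the sets of $a$ for which $s_*<0$ with $z_1(s_*)=1$, respectively $-1$, are open, disjoint and nonempty. They cannot cover the interval.

For (c), let $s_0$ be the minimum of $\min(s,s_*)$ over the trajectories in question, and take a reference trajectory attaining it. Its difference $\xi$ from any of the others solves $\dot\xi=(\nabla V+O(|\xi|+\kappa^3))\xi$. By $(\ast)$ and a continuity argument backward from time $s$, we get $|\xi|\le CL^4\rho\ll\kappa^2$ on $[s_0,s]$.

Hence $(\ast)$ bounds the linearized flow on $[s_0,s]$ along all these trajectories. With (3) and (a), this shows that each $\nu(s)$ equals $e^{L+s_0}$ up to a factor $L^C$. By (3) for differences, their initial points meet each line parallel to $(1,1)$ in a set of diameter at most $CL^4\rho e^{-L-s_0}$. Fubini's theorem and conservation of area finish the proof. ∎

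## 4. A weakly unstable shear flow

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $S=\{\pi/3\le|y|\le2\pi/3\}$. Let $C_S^\infty$ denote the smooth functions on $\mathbb T$ that vanish outside $S$. Fix a smooth, even, mean-zero $\Theta$ such that $w=-\Theta'$ lies in $C_S^\infty$ and is positive on $(\pi/3,2\pi/3)$. Define
$$\mathcal G_q=(q^2-\partial_y^2)^{\beta/2-1}=c\int_0^\infty t^{-\beta/2}e^{-q^2t}e^{t\partial_y^2}\,dt,\qquad U=\mathcal G_0w,\qquad\mathcal H_q=U-w\mathcal G_q .$$
The steady state $\Theta(X_2)$ has velocity $(U(X_2),0)$. A perturbation $\eta(X_2)e^{iqX_1}$ obeys the linearized equation $\partial_t\eta=-iq\mathcal H_q\eta$.

The function $U$ is odd. Since $e^{t\partial_y^2}w$ solves the Dirichlet heat equation on $(0,\pi)$, we have $U>0$ there and $U'(0)>0$.

**Lemma 4.** *There is $k_0>0$ such that, for every small $\sigma>0$, there are $k\in(\frac34k_0,k_0)$, a function $\eta\in C_S^\infty$, and a projection $\Pi$ on $C_S^\infty$ commuting with $\mathcal H_k$ and with complex conjugation, for which:*

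1. *$ik\mathcal H_k\eta=-\sigma\eta$ and $(\mathcal G_k\eta)(0)=-1$;*
2. *$(ik\mathcal H_k)^2=\sigma^2$ on $\operatorname{Ran}\Pi$;*
3. *$\mathcal H_k$ is invertible on $\ker\Pi$, and $\mathcal H_{jk}$ is invertible on $C_S^\infty$ for all integers $j\ge2$.*

*The function $\eta$, the operators $\Pi$ and $\mathcal H_k$, and these inverses are bounded in each Sobolev norm, uniformly in $\sigma$ and $j$.*

**Proof.** *The neutral wavenumber.* Let $a=w/U\ge0$ on $S$; this function is even. For $q>0$, the operator $\mathcal K_q=a^{1/2}\mathcal G_qa^{1/2}$ on $L^2(S)$ is compact and self-adjoint, and its kernel is positive almost everywhere. Its top eigenvalue is therefore simple, with a positive even eigenfunction. This eigenvalue is continuous and strictly decreasing in $q$. It tends to $0$ as $q\to\infty$, and to $\infty$ as $q\to0$ because of the zero Fourier mode. Let $k_0$ be the point where it equals $1$.

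We have $\mathcal H_q=U(1-a\mathcal G_q)$ and
$$(1-a\mathcal G_q)^{-1}=1+a^{1/2}(1-\mathcal K_q)^{-1}a^{1/2}\mathcal G_q .$$
So $\mathcal H_q^{-1}$ is uniformly bounded on $L^2(S)$ for $q\ge\frac32k_0$.

*A Jordan block at $k_0$.* On $L^2(S)$, $\mathcal H_q$ is a compact perturbation of multiplication by $U$, which is bounded away from zero on $S$. Its spectrum near $0$ thus consists of isolated eigenvalues of finite multiplicity.

The kernel of $\mathcal H_{k_0}$ is spanned by an even $\eta_0=ap_0$, where $p_0=\mathcal G_{k_0}\eta_0>0$. The kernel of the adjoint is spanned by $p_0/U$. The function $f_1=a^{1/2}p_0/U$ is odd, and $1-\mathcal K_{k_0}$ is positive and invertible on odd functions. Hence $\eta_1=a^{1/2}(1-\mathcal K_{k_0})^{-1}f_1$ solves $\mathcal H_{k_0}\eta_1=\eta_0$. The Jordan chain stops there, because
$$\langle\eta_0,p_0/U\rangle=0,\qquad\langle\eta_1,p_0/U\rangle=\langle(1-\mathcal K_{k_0})^{-1}f_1,f_1\rangle>0 .$$
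So $0$ has algebraic multiplicity two.

*Splitting.* For $k$ near $k_0$, $\mathcal H_k$ has exactly two eigenvalues, counted with multiplicity, in a small fixed disc about $0$. Let $\Pi$ be their Riesz projection. The pair is invariant under conjugation. It is also invariant under $c\mapsto-c$, since reflection in $y$ anticommutes with $\mathcal H_k$.

Suppose that $k<k_0$ and that one of them, $c$, is real. Put $a_c=w/(U-c)$. Then $1$ is an eigenvalue of $\mathcal G_k^{1/2}a_c\mathcal G_k^{1/2}$. By continuity from $(k_0,0)$ the second eigenvalue is below $1$, so $1$ is the top eigenvalue. But the even part of $a_c$ is $aU^2/(U^2-c^2)\ge a$. Testing with the even top eigenfunction for $c=0$ shows that the top eigenvalue exceeds $1$, a contradiction.

The pair is therefore $\pm i\sigma(k)/k$, where $\sigma(k)>0$ is continuous and tends to $0$ as $k\uparrow k_0$. Every small $\sigma$ is attained, and statement 2 follows.

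*Bounds.* The equation $(\mathcal H_q-c)\eta=f$ reads $\eta=(f+w\mathcal G_q\eta)/(U-c)$, and $\mathcal G_q$ gains $2-\beta$ derivatives uniformly for $q\ge k_0/2$. So the $L^2$ resolvent bounds extend to all Sobolev norms on $C_S^\infty$, and eigenfunctions are smooth. Integrating the resolvent around the fixed disc bounds $\Pi$ and the inverse on $\ker\Pi$.

As $k\to k_0$, unit eigenfunctions accumulate only at nonzero multiples of $\eta_0$. Since $p_0(0)>0$, the normalization in statement 1 costs a bounded factor. ∎

Given $\sigma$, set
$$\omega=\sigma^{11/12},\qquad\mu=\frac{\omega^2}{k^2U'(0)},\qquad d=\frac{\omega}{kU'(0)},\qquad L'=\sigma^{-1/36}. \tag{4}$$
Then $\kappa'=L'^{-3}=\sigma/\omega$. The model wave and its velocity are
$$P(T,X)=\Theta(X_2)+\mu e^{\sigma T}\operatorname{Re}\big(\eta(X_2)e^{ikX_1}\big),$$
$$u[P]=(U(X_2),0)+\mu e^{\sigma T}\nabla^\perp\operatorname{Re}\big(\mathcal G_k\eta(X_2)e^{ikX_1}\big).$$
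Note that $P$ is constant on the rectangle $\mathcal Q=\{|kX_1|\le20,\ |X_2|\le\frac12\}$.

**Lemma 5.** *Let $\sigma$ be small, and suppose $\|v-u[P]\|_{C^1(\mathcal Q)}\le\mu\sigma^{3/10}$ for $-L'/\omega\le T\le0$. Then in the variables $s=\omega T$, $z=(kX_1,X_2/d)$, the field $v$ satisfies (S3) with $L'$ and $\kappa'$.*

**Proof.** The transformed field is $V=(kv_1/\omega,\ v_2/(k\mu))$, because $d\omega=k\mu$. Taylor expansion at $X_2=0$ gives, in $C^1(Q)$,
$$V_1=z_2+O(\omega),\qquad V_2=e^{\kappa's}\sin z_1+O(d+\sigma^{3/10}).$$
Both errors are much smaller than $\kappa'^3=\sigma^{1/4}$. ∎

**Proof of Proposition 2(a).** Take $\sigma$ small, $G=\sigma^{-5}$ and $h=\sigma^4$. Let $g_0\in C_c^\infty(B(0,1))$ equal $1$ near $0$, and put
$$\theta=\psi_\ell*\big[Gh^\beta\chi(2t+2)\,g_0(x)\,P(Gt,x/h)\big],\qquad\ell=\sigma^{100}.$$
Apply (2) with $J=1$ to each Fourier mode of $P$. In the variables $T=Gt$, $X=x/h$, the velocity for $t\ge-\frac14$ is $u[P]+O(h)$ in $C^1(\mathcal Q)$. Lemma 5 gives (S3) with length $L'$, rate $\omega G$, centre $0$ and $\Gamma=h\operatorname{diag}(1/k,d)$.

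The function $\theta$ is constant on the zone, and its maximal gradient is of order $Gh^{\beta-1}$. This gives (S2). All parameters are bounded by fixed powers of $L'$, which gives (S1) and the bounds on the rate and on $\Gamma$. ∎

## 5. Calculus on the filament

Fix $r\ge2$ and a stage $\theta$ of large length $L$. Put $\beta_0=\min(\beta,1)$ and
$$N=e^L,\qquad\sigma=N^{-\beta_0^2/(48r)},\qquad h=\sigma^4,\qquad M=\sigma^{-24/\beta_0},\qquad\varepsilon=\frac1{hM},\qquad A=\frac{\sigma^{-5}}{(MN)^\beta}.$$
The new blob will have amplitude $A$ and frequency $M$, and it will be compressed by a factor of about $N$. We have
$$M\le N,\qquad AM^r\le N^{-\beta/2},\qquad\varepsilon\le\varepsilon M^{1-\beta_0}=\sigma^{20}. \tag{5}$$
We use Lemma 4 and (4) with this $\sigma$.

**Convention.** $X\lesssim Y$ means $X\le CR^CY$, where $C$ depends only on $\beta$, $r$ and the number of derivatives involved. It never depends on $L$ or on the stage. We write $X\approx Y$ if $X\lesssim Y\lesssim X$. Thus $L\lesssim1$. Since $R=N^{o(1)}$, any fixed positive power of $\sigma$ absorbs these factors for large $L$. Every iteration below has a number of steps depending only on $\beta$ and $r$.

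Write $u=u[\theta]$ and $D=\partial_t+u\cdot\nabla$. The estimates below use only that $u$ is divergence-free, satisfies (S3) with $2\kappa^3$, and obeys
$$|\partial_t^l\partial_x^\gamma u|\lesssim h^{-l}. \tag{6}$$
The last property follows from (S1).

### 5.1. Geometry

At time $-\tau$, take the discs $|z|<\kappa/4$, $|z|\le\kappa/2$ and $|z|<\kappa$. Let $O_t\subset\Sigma_t\subset\Omega_t$ be their images under the flow of $u$. By Lemma 3(a), they lie in $Z_t$ at distance at least $3/R$ from its boundary.

Let $Dg=D\varphi_2=0$. Initially $\varphi_2=z_1-z_2$, and $g$ is a standard cutoff equal to $1$ on $O_{-\tau}$ and supported in $\Sigma_{-\tau}$. Put
$$n(t,x)=|\nabla\varphi_2(t,x)|.$$
The vector $\nabla^\perp\varphi_2$ is carried by the linearized flow and starts parallel to $\Gamma(1,1)$. Lemma 3(a) therefore gives $n\approx\nu$. In particular $1\lesssim n\lesssim N$, and $n(t')\lesssim n(t)$ along trajectories for $t'\le t$.

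Let $x_*(t)$ be the trajectory of Lemma 3(b). Then $\varphi_2(t,x_*(t))=0$, and
$$n_0:=n(0,x_*(0))\approx N,\qquad G:=A(Mn_0)^\beta\approx\sigma^{-5}.$$

The backward flow $\Psi$ from time $t$ to time $t'\le t$ satisfies, on $\Omega_t$,
$$|\partial^\gamma\Psi(x)|\lesssim\frac{n(t,x)^{|\gamma|}}{n(t',\Psi(x))}\qquad(|\gamma|\ge1). \tag{7}$$
For $|\gamma|=1$ this is Lemma 3(a), since a $2\times2$ matrix of determinant one has the same norm as its inverse. For $|\gamma|\ge2$, differentiate the flow equation and use induction. The source at an intermediate time $t''$ is $\lesssim n(t)^{|\gamma|}/n(t'')^2$, and propagating it to $t'$ costs $\lesssim n(t'')/n(t')$. This proves (7).

Consequently $|\partial^\gamma\varphi_2|+|\partial^\gamma g|\lesssim n^{|\gamma|}$ and $|\nabla(1/n)|\lesssim1$. A continuity argument along segments now gives a number $c_*\approx1$ with the following properties. For $x\in\Sigma_t$, the disc $B(x,c_*/n(t,x))$ lies in $\Omega_t$, and $n$ varies on it by at most a factor $2$. For $x=x_*(t)$, this disc lies in $O_t$.

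For a function $F(t,x,Y)$, with $Y\in\mathbb T^2$, and a positive weight $b$, write $F=\mathcal O(b)$ if
$$|\partial_x^\gamma D^l\partial_Y^{\gamma'}F|\lesssim b\,(n/h)^{|\gamma|}h^{-l}\qquad\text{for }x\in\Sigma_t\text{ and all }\gamma,l,\gamma' .$$
By (6), the order of the derivatives does not matter. These bounds multiply under products. By (7), the spatial bounds are preserved by forward transport. Until §7, the weights called $b$ and $b'$ depend only on $t$.

Near $x_*$ we need a second phase for a short time. Put $t_1=L^2/(\sigma G)\approx h$. Let $(e_1,e_2)$ be the positively oriented orthonormal frame with $\nabla\varphi_2(0,x_*(0))=n_0e_2$. On $[-t_1,0]$ define $\varphi_1$ by
$$D\varphi_1=0,\qquad\varphi_1(0,x)=kn_0\,e_1\cdot(x-x_*(0)).$$
The *core* $C_t$ is the image of the closed disc $\overline B(x_*(0),h/n_0)$ under the flow from time $0$ to time $t$. Set $C_t=\emptyset$ for $t<-t_1$.

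On $[-t_1,0]$, the differential of the flow differs from the identity by $\lesssim h$, and its higher derivatives are $\lesssim1$. Also $D\nabla\varphi_i=-(\nabla u)^{T}\nabla\varphi_i$. Hence $C_t\subset B(x_*(t),2h/n_0)$, and
$$\nabla\varphi_1=n_0(ke_1+\mathcal O(h)),\qquad\nabla\varphi_2=n_0(e_2+\mathcal O(h))\qquad\text{on }B(x_*(t),3h/n_0)\subset O_t . \tag{8}$$

### 5.2. Profiles and their velocity

A *profile* is a smooth real function $F(t,x,Y)=\sum_{j\in\mathbb Z^2}F_j(t,x)e^{ij\cdot Y}$ that vanishes for $x\notin\Sigma_t$ and is independent of $Y_1$ for $x\notin C_t$. Write $\langle F\rangle=F_0$ and
$$F^\sharp(t,x)=F(t,x,M\varphi_1,M\varphi_2),\qquad\mathcal D=\nabla_x+\mathcal D_Y,\qquad\mathcal D_Y=M\sum_i\nabla\varphi_i\,\partial_{Y_i}.$$
Then $\nabla F^\sharp=(\mathcal DF)^\sharp$ and $DF^\sharp=(DF)^\sharp$.

Let $\xi_j=M\nabla(j\cdot\varphi)$. By (8), $|\xi_j|\approx|j|Mn$ near the support of $F_j$. Let $\varrho_j(x,x')$ be $Mj\cdot\varphi(x')$ minus its first-order Taylor polynomial at $x$.

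Put $p=4r+10$, and fix $J=J(\beta,r)$ with $M^{-J/2}\le N^{-p-7}$. Define the approximate velocity
$$\mathcal UF=u[\langle F\rangle]+\sum_{j\ne0}e^{ij\cdot Y}\sum_{|\gamma|<J}\frac{\partial^\gamma m(\xi_j(x))}{\gamma!}\,(-i\partial_{x'})^\gamma\big[F_j(x')e^{i\varrho_j(x,x')}\big]_{x'=x}.$$
This is real. Write it as $u[\langle F\rangle]+\mathcal U_0F+\mathcal U_1F$, where $\mathcal U_0F=\sum_{j\ne0}m(\xi_j)F_je^{ij\cdot Y}$ collects the terms with $\gamma=0$.

**Lemma 6.** *Let $F=\mathcal O(b)$ be a profile.*

(a) $\mathcal U_0F=\mathcal O(b(Mn)^{\beta-1})$ *and* $\mathcal U_1F=\mathcal O(\varepsilon b(Mn)^{\beta-1})$.

(b) *If $b\lesssim1$, then $\|u[F^\sharp]-(\mathcal UF)^\sharp\|_\infty\lesssim N^{-p-2}$.*

(c) *If $\beta\ge1$ and $F$ is independent of $Y$, then $u[F]=\mathcal O(M^{1-\beta_0}b(Mn)^{\beta-1})$.*

The factor $M^{1-\beta_0}$ equals $1$ in (c). We keep it for use in §7.

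**Proof.** (a) We have $\partial^\gamma m(\xi_j)=\mathcal O((|j|Mn)^{\beta-1-|\gamma|})$. Each derivative that falls on $F_j$ therefore gains $(n/h)/(Mn)=\varepsilon$. At $x'=x$, only derivatives of $\varrho_j$ of order $q\ge2$ survive. Each such factor is $\mathcal O(|j|Mn^q)$ and gains $M^{1-q}\le\varepsilon$. The sums converge because $F_j$ decays faster than any power of $|j|$.

(b) Since $n$ is slowly varying, there is a standard partition of unity on $\Sigma_t$ subordinate to discs $B(x_i,\rho_i)$, where $\rho_i=M^{-1/2}/n(x_i)$. It has bounded overlap, and its derivatives of order $\gamma$ are $O(\rho_i^{-|\gamma|})$ [20, §1.4]. There are $\lesssim MN^2$ discs.

Fix $j\ne0$, a piece $a$ of $F_j$ in one disc, and an evaluation point $x$. Put $\bar x=x$ if $x\in B(x_i,2\rho_i)$, and $\bar x=x_i$ otherwise. Since $h^{-1}\le M^{1/2}$ and $Mn^2\rho_i^2\approx1$, the derivatives of order $\gamma$ of $ae^{i\varrho_j(\bar x,\cdot)}$ are $\lesssim|j|^{-4}\rho_i^{-|\gamma|}$.

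Apply (2) with $\xi=\xi_j(\bar x)$. The sum in (2) is exactly this piece's contribution to $(\mathcal UF)^\sharp(x)$; when $\bar x\ne x$ both vanish. The error is $\lesssim|j|^{-3}MN\cdot M^{-J/2}$. Summing over the discs and over $j$ gives $N^5M^{-J/2}\le N^{-p-2}$.

(c) Split $K$ into smooth odd dyadic pieces supported where $|x-x'|\sim\rho$. Only $\rho\le10$ matters. By incompressibility, for any smooth kernel $\mathsf k$,
$$D\!\int\mathsf k\,F\,dx'=\int\Big[\big(\partial_t+u(x)\cdot\nabla_x+u(x')\cdot\nabla_{x'}\big)\mathsf k\Big]F\,dx'+\int\mathsf k\,DF\,dx' .$$
We have $|u(x)-u(x')|\lesssim\rho$, and (6) gives the corresponding bounds for the derivatives of $u$. So each application of $D$ preserves the support and the scale-$\rho$ bounds of a piece, whose size is $\rho^{-1-\beta}$, up to a factor $\lesssim h^{-1}$. It also preserves the property $\int\mathsf k\,dx'=0$.

For $\rho\le h/n(x)$, take $x$-derivatives with $x-x'$ fixed and use the zero integral. Apart from the allowed derivative costs, the piece contributes $\lesssim b\rho^{2-\beta}n/h$.

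For $\rho>h/n(x)$, put the $x$-derivatives on the kernel. Each costs $\lesssim n/h$, and the piece contributes $\lesssim b\rho^{1-\beta}$. There are $O(L)$ such pieces.

For $\beta\ge1$ the total is $\lesssim b(n/h)^{\beta-1}\le b(Mn)^{\beta-1}$. ∎

### 5.3. The nonlinearity

Let $\mathcal P(b)$ be the class of profiles with
$$F=\mathcal O(b),\qquad\langle F\rangle=\mathcal O(\sigma^{-10}\varepsilon b).$$
For such $F$, Lemma 6(c) and (5) give $u[\langle F\rangle]=\mathcal O(\sigma^{10}b(Mn)^{\beta-1})$. Define the profiles
$$\mathcal B(F,F')=A\,\mathcal UF\cdot\mathcal DF',\qquad\mathcal B_0(F,F')=A\,\mathcal U_0F\cdot\mathcal D_YF' .$$

**Lemma 7.** *The profile $\mathcal B_0(F,F')$ has zero mean in $Y$, and it vanishes at any $(t,x)$ where $F$ and $F'$ are both independent of $Y_1$. If $F\in\mathcal P(b)$ and $F'\in\mathcal P(b')$, then*
$$\mathcal B_0(F,F')\in\mathcal P(Gbb'),\qquad(\mathcal B-\mathcal B_0)(F,F')\in\mathcal P(\sigma^{10}Gbb').$$

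**Proof.** The first two claims follow from $m(\xi)\cdot\xi=0$. The bound on $\mathcal B_0$ follows from $A(Mn)^\beta\lesssim G$. Finally,
$$\mathcal B-\mathcal B_0=A\,\mathcal U_1F\cdot\mathcal D_YF'+A\,\mathcal UF\cdot\nabla_xF'+A\,u[\langle F\rangle]\cdot\mathcal D_YF' .$$
The first two terms are $\mathcal O(\varepsilon Gbb')$. The third is $\mathcal O(\sigma^{10}Gbb')$ and has zero mean. ∎

## 6. Proof of Proposition 2(b) for $\beta\ge1$

The assumption $\beta\ge1$ enters only through Lemma 6(c).

### Step 1. The filament

Let $\mathcal T$ denote integration along trajectories from time $-\tau$. It preserves $\mathcal P(b)$ for constant $b$. Define profiles independent of $Y_1$ by
$$F^0=\chi(\lambda t+L)\,g\,\Theta(Y_2),\qquad F^{i+1}=F^0-\mathcal T\mathcal B(F^i,F^i).$$
We have $F^0\in\mathcal P(1)$, because $\Theta$ has mean zero. On these profiles $\mathcal B_0=0$, and $\sigma^{10}G\approx\sigma^5$. Lemma 7 and induction give $F^{i+1}-F^i\in\mathcal P(\sigma^{5(i+1)})$. Take $F=F^i$ with $i=i(\beta,r)$ large. Then
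$$DF+\mathcal B(F,F)=DF^0+\mathcal O(N^{-p}),\qquad F-F^0\in\mathcal P(\sigma^5). \tag{9}$$

Call a profile *admissible* if it vanishes whenever $x\in O_t$ and $Y_2\notin S$. The profile $\mathcal DF^0$ is admissible, and $\mathcal B(\cdot,F')$ is admissible whenever $\mathcal DF'$ is. By induction, $F-F^0$ and $\mathcal DF$ are admissible.

### Step 2. The linearized operator and an approximate inverse

We now work on $[-t_1,0]$, where $F^0=g\Theta$. Let $\mathcal L$ act on the mode $e^{ijY_1}$, $j\in\mathbb Z$, as $ijk\mathcal H_{|j|k}$ in the variable $Y_2$, and as zero when $j=0$. For admissible $W\in\mathcal P(b)$ we claim that
$$\mathcal NW:=\mathcal B(F,W)+\mathcal B(W,F)-G\mathcal LW\in\mathcal P(\sigma^4Gb). \tag{10}$$
By Lemma 7 and (9), we may replace $\mathcal B$ by $\mathcal B_0$ and $F$ by $F^0$. Outside the core, all remaining terms vanish. In the core $g=1$, and replacing $\nabla\varphi_1,\nabla\varphi_2$ by $n_0ke_1,n_0e_2$ turns $\mathcal B_0(\Theta,W)+\mathcal B_0(W,\Theta)$ into exactly $G\mathcal LW$. By (8), the error is $\mathcal O(hGb)$, and it has zero mean. This proves (10).

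Split each profile into its odd and even modes in $Y_1$, and put $E(t)=e^{\sigma Gt}\le1$. Define two classes of admissible profiles:
$$\mathcal X(b):\quad W_{\rm odd}\in\mathcal P(bE),\qquad W_{\rm even}\in\mathcal P(\sigma^{1/2}bE);$$
$$\mathcal Y(b):\quad f_{\rm odd}\in\mathcal P(\sigma^2GbE),\qquad f_{\rm even}\in\mathcal P(\sigma^{3/2}GbE).$$
The map $\mathcal N$ preserves parity, and parities add under $\mathcal B$. By (10) and Lemma 7,
$$\mathcal N:\mathcal X(b)\to\mathcal Y(\sigma^2b),\qquad\mathcal B:\mathcal X(b)\times\mathcal X(b')\to\mathcal Y(\sigma^{-3/2}bb'). \tag{11}$$

**Lemma 8.** *There is a linear map $\mathcal S:\mathcal Y(b)\to\mathcal X(b)$ such that $(D+G\mathcal L)\mathcal Sf-f\in\mathcal Y(\sigma b)$.*

**Proof.** Recall that $\sigma G\approx h^{-1}$. The modes $j\ne0$ of $f$ are supported in the core, so as functions of $Y_2$ they lie in $C_S^\infty$. We treat three components separately.

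*The mode $j=0$.* Integrate along trajectories from $-t_1$. This solves the equation exactly. Since $\int_{-t_1}^tE\le E(t)/(\sigma G)$, the result lies in $\mathcal P(\sigma^{1/2}bE)$.

*The $\operatorname{Ran}\Pi$ part of the modes $j=\pm1$.* Use Duhamel's formula along trajectories from $-t_1$. This also solves the equation exactly. By Lemma 4, on this subspace
$$e^{-Gt\mathcal L}=\cosh(\sigma Gt)-\sigma^{-1}\sinh(\sigma Gt)\,\mathcal L .$$
For $t\ge0$, its $l$-th time derivative has norm at most $C\sigma^{-1}(\sigma G)^le^{\sigma Gt}$. The solution is therefore $\mathcal O(\sigma^{-1}t_1\,\sigma^2GbE)=\mathcal O(L^2bE)=\mathcal O(bE)$.

*The rest.* Put $\mathcal Sf=(G\mathcal L)^{-1}f$, using Lemma 4. This lies in $\mathcal X(b)$. The error is $(G\mathcal L)^{-1}Df$, which gains the factor $(Gh)^{-1}\approx\sigma$ over $f$.

All three operations preserve reality, admissibility and the support conditions on profiles. ∎

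### Step 3. The growing wave

Let $g_1$ be transported by $u$ and equal at time $0$ to a standard cutoff that is supported in $C_0$ and is $1$ on $B(x_*(0),h/2n_0)$. Put
$$W^0=\mu E\,g_1\operatorname{Re}\big(\eta(Y_2)e^{iY_1}\big)\in\mathcal X(\mu).$$
Then $(D+G\mathcal L)W^0=0$. We want to make the residual
$$\mathcal R(W)=(D+G\mathcal L)W+\mathcal NW+\mathcal B(W,W)$$
small. By (4), $\mu\sigma^{-3/2}\approx\sigma^{1/3}$. So (11) gives $\mathcal R(W^0)\in\mathcal Y(\mu\sigma^{1/3})$.

Set $W^{i+1}=W^i-\mathcal S\mathcal R(W^i)$. Suppose $W^i\in\mathcal X(\mu)$ and $\mathcal R(W^i)\in\mathcal Y(b)$ with $b\le\mu$. Then Lemma 8 and (11) give
$$\mathcal R(W^{i+1})\in\mathcal Y\big((\sigma+\sigma^2+\mu\sigma^{-3/2})b\big)=\mathcal Y(\sigma^{1/3}b).$$
After finitely many steps we obtain $W$ with
$$W-W^0\in\mathcal X(\mu\sigma^{1/3}),\qquad\mathcal R(W)=\mathcal O(N^{-p}).$$

Define
$$\bar F=F+\chi(\sigma G(t+t_1))\,W,\qquad\vartheta=A\bar F^\sharp,$$
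and extend $\vartheta$ by zero to $t<-\tau$. On $[-t_1,0]$, the cutoff differs from $1$ only where $E\le e^{1-L^2}=eN^{-L}$. Hence, on the whole window,
$$D\bar F+\mathcal B(\bar F,\bar F)=DF^0+\mathcal O(N^{-p}). \tag{12}$$
Since $\bar F=\mathcal O(1)$, we also have
$$\|\partial_{t,x}^\gamma\vartheta\|_\infty\lesssim A(MN)^{|\gamma|}\le N^{2|\gamma|}. \tag{13}$$
By interpolation, $\|\vartheta(t)\|_{C^{\beta-\beta/r}}\lesssim\sigma^{-5}N^{-\beta/r}\le N^{-\beta/(2r)}$.

### Step 4. The force

We have
$$\mathcal E(\theta+\vartheta)-\mathcal E(\theta)=A(DF^0)^\sharp+u[\vartheta]\cdot\nabla\theta+\mathsf e,$$
where $\mathsf e=D\vartheta+u[\vartheta]\cdot\nabla\vartheta-A(DF^0)^\sharp$. We bound the three terms in $C^r_{t,x}$.

The first is supported where $\lambda t+L\le1$. There $n\lesssim1$, so its norm is $\lesssim AM^r$.

The second is supported at distance at least $3/R$ from $\Sigma_t$, by (S2). At such points, incompressibility gives
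$$\partial_t^l\partial_x^\gamma u[\vartheta](x)=\int(\partial_t+u(x')\cdot\nabla_{x'})^l\big[\partial^\gamma K(x-x')\,\vartheta(t,x')\big]\,dx' .$$
This is $\lesssim Ah^{-l}$ in absolute value. So the second term also has norm $\lesssim AM^r$.

For the third, (12) and Lemma 6(b) give $\|\mathsf e\|_\infty\lesssim N^{-p}$, and (13) gives $\|\mathsf e\|_{C^{2r}}\lesssim N^{4r+4}$. Interpolation yields $\|\mathsf e\|_{C^r}\lesssim N^{-3}$.

By (5), the total is $\lesssim N^{-\beta/2}$. Now put
$$\theta'=\theta+\psi_\ell*\vartheta,\qquad\ell=N^{-10r-20}.$$
By (13), the mollification changes the force in $C^r$, and the scalar and the velocity in $C^1$, by $\lesssim N^{-10}$. The inequality in Proposition 2(b) follows for large $L$. At time $t$, the support of $\theta'-\theta$ is within distance $\lesssim\ell$ of $\Sigma_t$, so it lies in $Z_t$.

### Step 5. The new stage

Use the variables $T=Gt$ and $X=Mn_0(x-x_*(t))$, with components in the frame $(e_1,e_2)$. Take $L'$ from (4), and set
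$$\lambda'=\omega G,\qquad c'=x_*,\qquad\Gamma'z=(Mn_0)^{-1}(k^{-1}z_1e_1+d\,z_2e_2).$$
The length $L'$ is a fixed positive power of $N$. So $L'\ge2L$, and $R'=e^{\sqrt{L'}}$ exceeds any fixed power of $N$. This gives $L'\le\lambda'\le R'$ and $\|\Gamma'^{\pm1}\|\le R'$. Also $\sigma G\tau'=L'^{-2}$. Thus $\tau'\le\tau/2$, and the cutoff in $\bar F$ equals $1$ on the new window. The new zone lies in the core, hence in $Z_t$.

*Condition (S1).* Since $\|\vartheta\|_\infty\le1$, we have $\|\partial^\gamma(\psi_\ell*\vartheta)\|_\infty\le\|\partial^\gamma\psi\|_{L^1}\ell^{-|\gamma|}$ for every $\gamma$. As $R+\ell^{-1}\le R'$, (S1) holds. In particular, no derivatives are lost from one stage to the next.

*Condition (S2).* Both phases vanish at $x_*$. By (8), on bounded sets of $X$, the map $(M\varphi_1,M\varphi_2)$ differs from $(kX_1,X_2)$ by $\lesssim h$ in $C^1_X$. On $\mathcal Q$ we thus have $x\in O_t$ and $|M\varphi_2|<\pi/3$. By admissibility, $\vartheta=A\Theta(0)$ there for all $t\in[-t_1,0]$. Hence $\theta'$ is constant on $Z_t'$.

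At $X=(0,\pi/2)$ we have $|\nabla\theta'|\ge\frac12AMn_0\,w(\pi/2)$. If $\beta\le1$, this is at least $cG\ge\lambda'$.

*Condition (S3).* In the variables $(T,X)$ the velocity is
$$v=(Mn_0/G)\,(u[\theta']-\dot x_*).$$
We estimate it in $C^1_X(\mathcal Q)$. The old velocity $u(t,x)-u(t,x_*)$ contributes $\lesssim G^{-1}$. The new layer contributes $(Mn_0)^{1-\beta}(\mathcal U\bar F)^\sharp$, up to an error $\lesssim N^{-2}$; this follows from Lemma 6(b), (13) and interpolation.

On the new window, $\bar F-F^0-W^0\in\mathcal P(\sigma^5+\mu\sigma^{1/3})$, and $g=g_1=1$ on $\mathcal Q$. Lemma 6(a), the bound on the mean velocity in §5.3, and (8) now give
$$\|v-u[P]\|_{C^1(\mathcal Q)}\lesssim\sigma^4+\mu\sigma^{1/3}.$$
Since $\mu\approx\sigma^{11/6}$, the left side is at most $\mu\sigma^{3/10}$ for large $L$. Lemma 5 gives (S3). ∎

This proves Theorem 1 on $\mathbb R^2$ for SQG and for all $\beta\in[1,2)$.

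## 7. The case $0<\beta<1$

Now the mean of a profile can produce a long-range velocity that moves the filament by more than its width. We include this velocity in the background flow.

Using a radial cutoff, write $K=K^{\rm near}+K^{\rm far}$, where $K^{\rm near}$ is supported in $|x|\le R^{-2}$ and equals $K$ on $|x|\le R^{-2}/2$. Then $K^{\rm far}$ is divergence-free, and all its derivatives are $\lesssim1$. In the definition of $\mathcal U$, replace $u[\langle F\rangle]$ by $u^{\rm near}[\langle F\rangle]$. Lemma 6(b) then compares $u[F^\sharp]$ with $(\mathcal UF)^\sharp+u^{\rm far}[\langle F\rangle]$.

**The near field.** By Lemma 3(c), for $x\in\Sigma_t$ and $\rho\le4R^{-2}$,
$$n\approx n(t,x)\ \text{ on }\Sigma_t\cap B(x,\rho),\qquad|\Sigma_t\cap B(x,\rho)|\lesssim\rho/n(t,x). \tag{14}$$
Return to the proof of Lemma 6(c). The pieces with $\rho\le1/n$ contribute $\lesssim bn^{\beta-1}$ in total. By (14), each remaining piece of $K^{\rm near}$ contributes $\lesssim b\rho^{-\beta}/n\le bn^{\beta-1}$. Since $n^{\beta-1}=M^{1-\beta_0}(Mn)^{\beta-1}$, the conclusion of Lemma 6(c) holds for $u^{\rm near}$, and Lemma 7 follows.

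By (14), both statements also hold for weights of the form $b(t)\,n/N$. Covering $\Sigma_t$ by discs of radius $R^{-2}$, we also get
$$\int_{\Sigma_t}n\,dx\lesssim1. \tag{15}$$

**The far field of the filament.** Let $\mathcal V$ be the set of divergence-free fields $\tilde u\in C([-\tau,0];C^{J_1}(\overline B(0,2)))$ of norm at most $N^{-\beta/2}$. For $\tilde u\in\mathcal V$, the field $u[\theta]+\tilde u$ satisfies (S3) with $2\kappa^3$. Carry out Step 1 with this background velocity, and call the result $F_{\tilde u}$.

That step is a fixed finite composition of flow maps, spatial derivatives, smooth functions of $\nabla\varphi_2\ne0$, products and integrals. It uses no time derivatives of the velocity. So, for $J_1=J_1(\beta,r)$ large, $F_{\tilde u}$ depends continuously on $\tilde u$ in the uniform norm, and $|F_{\tilde u}|+h|DF_{\tilde u}|\lesssim1$.

Consider the continuous map
$$\tilde u\mapsto A\,u^{\rm far}[\langle F_{\tilde u}\rangle].$$
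Its values are divergence-free, with all spatial derivatives $\lesssim A\le N^{-\beta}$. By the differentiation formula of Step 4, with $K^{\rm far}$ in place of $K$, the time derivatives of these quantities are $\lesssim A/h$. So the map sends the closed convex set $\mathcal V$ into a compact subset of $\mathcal V$. Schauder's theorem gives a fixed point $\tilde u$.

The fixed point is smooth in $x$. The same formula expresses $\partial_t^l\partial_x^\gamma\tilde u$ using time derivatives of $\tilde u$ of order less than $l$. Induction on $l$ shows that $\tilde u$ is smooth and that $|\partial_t^l\partial_x^\gamma\tilde u|\lesssim Ah^{-l}$. Hence $u:=u[\theta]+\tilde u$ satisfies (6). We use this $u$ as the background in §§5–6, with $F=F_{\tilde u}$. The far field of $F$ is then accounted for exactly by $D$.

**The far field of the wave.** In the definitions of $\mathcal X$ and $\mathcal Y$, replace $E$ by $En/N$. We still have $W^0\in\mathcal X(\mu)$, because $n\approx N$ in the core. The bounds (11) persist because $n\lesssim N$. Lemma 8 persists because $n(t')\lesssim n(t)$ along trajectories for $t'\le t$.

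Add to $\mathcal R(W)$ the term $\mathcal B^{\rm far}(W,F+W)$, where
$$\mathcal B^{\rm far}(W,F')=A\,u^{\rm far}[\langle W\rangle]\cdot\mathcal DF' .$$
If $W\in\mathcal X(b)$, then (15) gives $u^{\rm far}[\langle W\rangle]=\mathcal O(bE/N)$. If moreover $F'=\mathcal O(b')$ and $\mathcal DF'$ is admissible, then
$$\mathcal B^{\rm far}(W,F')=\mathcal O(AM\,bb'En/N).$$
By (5), $AM\le M^{-1}\le\sigma^{-10}\varepsilon$. So this profile lies in $\mathcal Y(\sigma^3bb')$, and the iteration of Step 3 goes through with the same gain $\sigma^{1/3}$.

Up to the error in Lemma 6(b), the total velocity is now
$$u[\theta+\vartheta]=u+A(\mathcal U\bar F)^\sharp+A\,u^{\rm far}[\langle\bar F-F\rangle],$$
and (12) holds with $\mathcal B^{\rm far}(\bar F-F,\bar F)$ added on the left. Step 4 therefore applies, with $u[\vartheta]-\tilde u$ in place of $u[\vartheta]$ in the definition of $\mathsf e$. In Step 5, the last term of the velocity contributes $\lesssim AM\le\sigma^{24}$, which is negligible. This proves Proposition 2(b) for $0<\beta<1$. ∎

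## 8. The torus

By scaling, take the torus of side $10$. All our scalars are supported in $B(0,2)$. On $B(0,5)$, the periodic kernel differs from $K$ by a smooth divergence-free kernel. To see this, cut $m$ off near $\xi=0$. This changes $K$ by a smooth function, leaves the nonzero lattice frequencies unchanged, and produces a kernel that decays rapidly with its derivatives and can be periodized.

The extra smooth kernel is harmless at each point where $u[\cdot]$ was used:

- In Lemma 6(b) and in the first stage, it acts on oscillatory pieces, and integration by parts puts its contribution within the stated errors.
- In Lemma 6(c) it contributes $\mathcal O(b)$, which is allowed for $\beta\ge1$.
- For $\beta<1$ we include it in $K^{\rm far}$.
- The bound (6) and the estimates of Step 4 are unchanged.

This completes the proof of Theorem 1. ∎

## References

1. P. Constantin, A. Majda, E. Tabak, *Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar*, Nonlinearity 7 (1994).
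2. A. Kiselev, F. Nazarov, A. Volberg, *Global well-posedness for the critical 2D dissipative quasi-geostrophic equation*, Invent. Math. 167 (2007).
3. L. Caffarelli, A. Vasseur, *Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation*, Ann. of Math. 171 (2010).
4. A. Kiselev, *Nonlocal maximum principles for active scalars*, Adv. Math. 227 (2011).
5. S. He, A. Kiselev, *Small-scale creation for solutions of the SQG equation*, Duke Math. J. 170 (2021).
6. A. Castro, D. Córdoba, *Infinite energy solutions of the surface quasi-geostrophic equation*, Adv. Math. 225 (2010).
7. A. Kiselev, L. Ryzhik, Y. Yao, A. Zlatoš, *Finite time singularity for the modified SQG patch equation*, Ann. of Math. 184 (2016).
8. A. Zlatoš, *Local regularity and finite time singularity for the generalized SQG equation on the half-plane*, arXiv preprint (2023).
9. J. Jeon, A. Zlatoš, *Well-posedness and finite time singularity for touching g-SQG patches on the plane*, arXiv:2509.01687.
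10. D. Córdoba, Ó. Domínguez, J. Lucas-Manchón, L. Martínez-Zoroa, *Blow-up at finite time for the generalized SQG equations in the Sobolev well-posedness regime*, arXiv:2608.17192.
11. D. Córdoba, L. Martínez-Zoroa, *Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,1/2-\epsilon}\cap L^2$ force*, arXiv:2309.08495; *Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source*, arXiv:2410.22920.
12. L. Alpöge, T. Buckmaster, M. P. Coiculescu, *Extending the Córdoba–Martínez-Zoroa IPM blow-up to uniformly space-time smooth forcing*, arXiv:2609.16470.
13. L. Alpöge, T. Buckmaster, *Blowup for the Boussinesq equations with smooth forcing*; *Blowup for the Euler equations with smooth forcing*, manuscripts (2026).
14. OpenAI, *Finite time blowup for the Euler equation*, preprint (2026).
15. F. Zheng, *Finite-time blowup of the IPM equation from smooth initial data without forcing*, arXiv:2610.06544; M. Dai, *Finite-time blowup for 2D unforced IPM*, arXiv:2610.06712.
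16. R. K. Scott, *A scenario for finite-time singularity in the quasigeostrophic model*, J. Fluid Mech. 687 (2011); R. K. Scott, D. G. Dritschel, *Numerical simulation of a self-similar cascade of filament instabilities in the surface quasigeostrophic system*, Phys. Rev. Lett. 112 (2014).
17. Z. Lin, *Instability of some ideal plane flows*, SIAM J. Math. Anal. 35 (2003).
18. E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).
19. R. T. Seeley, *Extension of $C^\infty$ functions defined in a half space*, Proc. Amer. Math. Soc. 15 (1964).
20. L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.
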